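\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{subsection}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{construction}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}

\newcommand\cC{\mathcal{C}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cX{\mathcal{X}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\fA{\mathfrak{A}}
\newcommand\fS{\mathfrak{S}}
\newcommand\oM{\overline{M}}
\newcommand\Hur{\operatorname{Hur}}
\newcommand\tr{\operatorname{tr}}
\newcommand\age{\operatorname{age}}

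\begin{document}

\title[Kodaira dimension of Hurwitz spaces]{On the Kodaira dimension of the space of Galois covers branched in a class of involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a finite group generated by a conjugacy class of involutions. We show that, outside an explicit list of exceptions, the Hurwitz spaces of $G$-covers of the line with sufficiently many unordered branch points in this class are of general type. No nonabelian simple group is an exception.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

All varieties and stacks below are defined over the complex numbers.

\subsection{Hurwitz spaces}

Let $G$ be a finite group and $c\subset G$ a conjugacy class which generates $G$. A \emph{$(G,c)$-cover with $b$ branch points} is a morphism
\[
f: C\to \PP^1
\]
together with a faithful action of $G$ on $C$, such that
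\begin{enumerate}
\item $C$ is a smooth connected projective curve and $f$ is the quotient by $G$;
\item $f$ has exactly $b$ branch points;
\item the local monodromy at every branch point lies in $c$.
\end{enumerate}
The branch points are not ordered, and isomorphisms of covers may act nontrivially on $\PP^1$. The coarse moduli space $\Hur_b(G,c)$ is finite over $M_{0,b}/\fS_b$. Its irreducible components correspond to the braid orbits of generating tuples $(g_1,\dots,g_b)\in c^b$ with product $1$, taken up to conjugation.

Rational points of these spaces govern the regular inverse Galois problem \cite{FV}. It is a classical problem to decide for which groups they are unirational, that is, for which groups the general cover can be written down with free parameters.

\subsection{Main result}

We treat this problem for classes of involutions in arbitrary finite groups.

\begin{thm}\label{thm:main}
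Let $G$ be a finite group generated by a conjugacy class $c$ of involutions. Suppose that none of the following holds:
\begin{enumerate}
\item $G$ is solvable and $|c|\le 12$;
\item $G/Z(G)\cong\fS_d$ with $5\le d\le 9$, and $c$ maps bijectively onto the transpositions;
\item $G/Z(G)\cong A\rtimes\{\pm1\}$, where $A$ is an abelian group of odd order generated by two elements.
\end{enumerate}
Then there is a number $b_0(G)$ such that, for $b\ge b_0(G)$, every irreducible component of $\Hur_b(G,c)$ is of general type.
\end{thm}

The group theory is contained in Proposition \ref{prop:gap}, and the geometry in Theorem \ref{thm:criterion}.

\begin{corollary}\label{cor:simple}
For every nonabelian finite simple group $G$, every class $c$ of involutions in $G$, and all large $b$, each component of $\Hur_b(G,c)$ is of general type. In particular, none is unirational.
\end{corollary}

\begin{remark}
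The geometric argument uses a single numerical invariant of $(G,c)$. Join two elements of $c$ by an edge when they do not commute. Outside case (3), the conclusion of Theorem \ref{thm:main} holds as soon as the Laplacian of this graph has spectral gap greater than $9$.
\end{remark}

\begin{remark}
Some exceptions are necessary. For transpositions in $\fS_d$ with $d\le5$, the Hurwitz spaces are unirational for all $b$ \cite{AC}. We do not claim that the list is minimal, and we prove nothing about its members. Cases (1) and (2) contain only finitely many groups $G/Z(G)$. In case (3), one of the strict inequalities of Section \ref{sec:coefficients} becomes an equality. Classes of elements of order greater than two are not treated.
\end{remark}

\begin{remark}
Earlier work mostly concerns symmetric groups. For $d\ge 6$, unirationality has been proved in a number of small genera; see \cite{Geiss,ST}, where the question of large genus is discussed. Farkas and Mullane \cite{FM} proved that the canonical class of the Hurwitz stack is big when the branch points are \emph{ordered}. Covers with monodromy $W(E_6)$ and $24$ branch points are studied in \cite{ADFIO}. Positivity for ordered branch points does not descend to $\Hur_b(G,c)$, as the groups $\fS_3,\fS_4,\fS_5$ show.
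\end{remark}

\begin{remark}
The divisors of Section \ref{ss:maroni} are variants of the Maroni and syzygy divisors of \cite{Stankova,GK,DP}. Castryck, Vermeulen and Zhao \cite{CVZ} identified the syzygy bundles with bundles attached to representations of $\fS_d$, and the use of vertical twists to find boundary components of a Maroni divisor appears in \cite{GK}. The classes of Section \ref{ss:height} are height classes of normal functions, compare \cite{Hain}. Section \ref{sec:kodaira} is an argument of Reid--Tai type, as in \cite{HM}.
\end{remark}

\subsection{Organization of the paper}

Section \ref{sec:graph} bounds the spectral gap of the noncommuting graph. Section \ref{sec:divisors} constructs two kinds of pseudo-effective classes on the space of admissible covers. One comes from the Hodge index theorem, and the other from determinants of cohomology.

In Section \ref{sec:coefficients}, the spectral gap allows us to add the two so that their unfavorable terms cancel. This produces many logarithmic pluricanonical forms with prescribed vanishing along the boundary. In Section \ref{sec:kodaira}, we check that this vanishing compensates for the singularities of the Hurwitz space.

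\subsection{Notations}

From now on, $G$ is nonabelian, $c$ is a generating class of involutions, and $n=|c|$. We regard $\RR^c$ as a subspace of $\RR[G]$, with its standard norm $|\cdot|$. For a representation $V$ of $G$, put $\chi_V=\tr(g|V)/\dim V$, where $g\in c$. For $x\in\RR$, we write $\{x\}$ for the fractional part and $\|x\|$ for the distance to $\ZZ$.

The letter $C$ in an estimate denotes a constant depending only on $G$. For real divisor classes, $D_1\le D_2$ means that $D_2-D_1$ is pseudo-effective.

The half twist acts on a pair by $(g_1,g_2)\mapsto(g_2,g_2^{-1}g_1g_2)$. The full twist acts on a tuple with product $\sigma$ by $g_i\mapsto\sigma^{-1}g_i\sigma$. For involutions $g_1,g_2$, we write $\rho=g_1g_2$ and denote its order by $m$. Then $j$ half twists send $(g_1,g_2)$ to $(g_1\rho^j,g_2\rho^j)$.

\section{The noncommuting graph}\label{sec:graph}

\subsection{Spectral estimates}

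Consider the graph on $c$ whose edges are the noncommuting pairs. It is regular, say of valency $\nu$. Let $\Lambda$ be its Laplacian, that is, $\nu I$ minus the adjacency matrix. Let $\lambda$ be the least eigenvalue of $\Lambda$ on the space $\RR^c_0$ of vectors with sum zero.

\begin{lemma}\label{lem:spectral}
The following hold.
\begin{enumerate}
\item $2\nu+2-n\le\lambda\le\nu+1\le n$.
\item If every nonzero $G$-stable subspace of $\RR^c_0$ has dimension at least $D$, then $\lambda\ge\nu-\sqrt{\nu(n-\nu)/D}$.
\item Let $(\bar G,\bar c)$ be a nonabelian quotient of $(G,c)$, with invariants $\bar\nu,\bar\lambda$, and put $\phi=n/|\bar c|$. If $\phi=1$, then $\lambda=\bar\lambda$. In general, $\lambda\ge\phi\cdot\min(\bar\lambda,\bar\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) On $\RR^c_0$, the Laplacians of the graph and of its complement add up to $n$. The eigenvalues of the second are at most $2(n-1-\nu)$. This gives the lower bound. The upper bound follows from $(n-1)\lambda\le\tr\Lambda=n\nu$.

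(2) The square of the adjacency matrix has trace $n\nu$. Hence $\nu^2+D(\nu-\lambda)^2\le n\nu$.

(3) The fibers of $c\to\bar c$ have $\phi$ elements. If $\phi=1$, the two graphs agree. In general, the graph on $c$ contains all pairs whose images do not commute. On $\RR^c_0$, the Laplacian of this subgraph has eigenvalues at least $\phi\bar\lambda$ on the functions which are constant on fibers, and eigenvalue $\phi\bar\nu$ on their orthogonal complement.
\end{proof}

\subsection{Minimal quotients}

We use the following theorem of Liebeck and Saxl \cite[Theorem 2]{LS}. In an almost simple primitive permutation group, every nontrivial element moves at least one third of the points, unless the group is $\fA_d$ or $\fS_d$ acting on the subsets of a given size. In the latter case, an involution exchanging two letters moves every subset containing just one of them. So it moves a proportion at least $2/d$ of the points.

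\begin{lemma}\label{lem:minimal}
Suppose that all proper quotients of $G$ are abelian. Then one of the following holds:
\begin{enumerate}
\item $G$ is dihedral of order $2p$, for an odd prime $p$, and $\lambda=n=p$;
\item $(G,c)$ is isomorphic to $\fS_d$ with its transpositions, $5\le d\le9$, and $\lambda=d$;
\item $\lambda>9$.
\end{enumerate}
In particular, $n\ge10$ unless $G$ is dihedral.
\end{lemma}

\begin{proof}
The commutator subgroup $G'$ is the unique minimal normal subgroup, and has index at most two. If it is abelian, we are in case (1). Otherwise $G'$ is $T$ or $T\times T$, for a nonabelian simple group $T$.

Suppose that $G'=T\times T$. Then $G=T\wr\langle g\rangle$ and $c=\{(t,t^{-1})g : t\in T\}$. Such an element commutes with $g$ exactly when $t^2=1$. By the Frobenius--Schur formula, the number of these $t$ is at most the sum of the character degrees of $T$. This sum is at most $1+(n-1)/3$, since all nontrivial degrees are at least $3$. Lemma \ref{lem:spectral}(1) gives $\lambda>n/3\ge20$.

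Now let $G$ be almost simple with socle $T$. Since $G=T\langle g\rangle$ for $g\in c$, the group $T$ is transitive on $c$. So in Lemma \ref{lem:spectral}(2) we may take for $D$ the least dimension of a nontrivial real representation of $T$. Moreover, $G$ acts faithfully and primitively on a system of maximal blocks in $c$, and $\nu/n$ is at least the proportion of blocks moved by $g$.

Suppose that $T$ is not alternating. Then $\nu\ge n/3$. The classification of linear groups of degree at most five \cite{Feit} gives $D\ge6$. Hence $\lambda\ge(1-1/\sqrt3)\nu$, which exceeds $9$ if $\nu\ge22$. If $\nu\le21$, then $n\le63$. The simple groups with a proper subgroup of index at most $63$ are listed in \cite[Appendix B]{DM}. Their involution classes \cite{Atlas} with $n\le63$ are the following.
\[
\begin{array}{c|cccccccc}
G& L_2(7)&L_2(7).2&L_2(8)&L_2(11)&U_3(3)&U_4(2)&U_4(2).2&Sp_6(2)\\ \hline
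n&21&28&63&55&63&45&36&63\\
\nu&16&24&56&48&56&32&20&32
\end{array}
\]
Only two have $\nu\le21$, and for both Lemma \ref{lem:spectral}(2) gives $\lambda>12$.

Finally let $T=\fA_d$. For transpositions, the graph is the line graph of the complete graph, and $\lambda=d$. The triple transpositions in $\fS_6$ give an isomorphic pair. For any class with $d\ge6$, we have $\nu\ge2n/d$ and $D\ge d-1$. So $\lambda>(1-1/\sqrt2)\cdot2n/d$, which exceeds $9$ if $n\ge16d$. The remaining classes are the double transpositions in $\fA_5,\fA_6,\fA_7$, the triple transpositions in $\fS_7$, the quadruple transpositions in $\fA_8$, and the outer involutions in $PGL_2(9)$. Their invariants $(n,\nu)$ are
\[
(15,12),\ (45,40),\ (105,96),\ (105,98),\ (105,80),\ (36,30).
\]
In each case, Lemma \ref{lem:spectral}(1) gives $\lambda\ge11$.
\end{proof}

\begin{proposition}\label{prop:gap}
Outside cases (1) and (2) of Theorem \ref{thm:main}, we have $\lambda>9$.
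\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:spectral}(3) to a minimal nonabelian quotient $\bar G$. If $\bar\lambda>9$, then $\bar\nu>8$ and we are done.

If $\bar G$ is as in Lemma \ref{lem:minimal}(2) and $\phi\ge2$, then $\lambda\ge2d\ge10$. If instead $\phi=1$, the kernel of $G\to\bar G$ centralizes $c$. It is then the center, and we are in case (2) of the theorem.

If $\bar G$ is dihedral of order $2p$, then $p\mid n$ and $\lambda\ge n(1-1/p)$. This exceeds $9$ when $n\ge13$. When $n\le12$, the fibers of $c\to\bar c$ have at most four elements. Then the image $G/Z(G)$ of $G$ in the permutations of $c$ is solvable, and we are in case (1).
\end{proof}

It is thus enough to prove Theorem \ref{thm:main} under the following condition.

\begin{assumption}\label{assu:main}
$\lambda>9$, and $G$ is not as in Theorem \ref{thm:main}(3).
\end{assumption}

By Lemma \ref{lem:spectral}(1), it implies $\nu\ge9$.

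\section{Divisors on the space of admissible covers}\label{sec:divisors}

\subsection{The boundary}

Fix a component $M$ of $\Hur_b(G,c)$. Let $\cX$ be a connected component, dominating $M$, of the stack of pointed admissible $G$-covers \cite{ACV,JKK}. Thus the branch points are ordered, and a point is chosen above each. Denote the universal cover by
\[
\cC\xrightarrow{\ f\ }\cP\xrightarrow{\ \pi\ }\cX,
\]
and the marked sections of $\pi$ by $s_1,\dots,s_b$.

The stack $\cX$ is smooth and proper. Its coarse space $X$ is finite over $\oM_{0,b}$, and \'etale over $M_{0,b}$. At a node with stabilizer of order $r$, the curves $\cC$ and $\cP$ have equations $xy=w$ and $x'y'=w^r$, where $w$ is a local coordinate on $\cX$. In particular, $\cC$ is smooth.

Let $\psi_i$, $\psi=\sum\psi_i$ and $\delta$ be the pullbacks of the usual classes on $\oM_{0,b}$. We have $\delta=\sum_\Delta\delta_\Delta$, where $\Delta$ runs through the irreducible boundary divisors of $\cX$ and $\delta_\Delta=r\Delta$.

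\begin{notation}\label{not:boundary}
Over a general point of $\Delta$, the base curve has two components. Let $Y$ be one with $k\le b/2$ markings. Choose a component $\widetilde Y$ of its preimage. We attach to $\Delta$ the following data.
\begin{enumerate}
\item The stabilizer $H\subset G$ of $\widetilde Y$. It is generated by the local monodromies $g_1,\dots,g_k$ at the markings of $Y$. Put $\sigma=g_1\cdots g_k$.
\item The average $\zeta\in\RR^c$ of the $H$-conjugates of $g_1+\dots+g_k$.
\item For a representation $W$ of $H$, the number
\[
a_W=\frac1{4\dim W}\sum_{i=1}^k\tr(1-g_i\,|\,W).
\]
\item The \emph{exponents} $\alpha\in[0,1)$ of $W$. Near the node, with local coordinate $z$, the bundle $(f_*\cO_{\widetilde Y}\otimes W)^H$ is $\bigoplus_\alpha z^\alpha\cO$. The numbers $e^{2\pi i\alpha}$ are the eigenvalues of $\sigma^{\pm1}$, and the sign will play no role. The degree of this bundle is $-\sum_\alpha(a_W+\alpha)$.
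\item The number
\[
\tau=\frac{16}{|H|}\sum_{W}\dim W\sum_\alpha\|a_W+\alpha\|^2,
\]
where $W$ runs through the irreducible representations of $H$. Those of dimension one contribute zero, because the degree in (4) is an integer.
\end{enumerate}
\end{notation}

Let $\partial X$ be the reduced boundary. The standard formulas on $\oM_{0,b}$, see \cite{KM}, give
\begin{equation}\label{equ:psi}
K_X+\partial X=\psi-\delta,\qquad \psi=\sum_\Delta\frac{k(b-k)}{b-1}\,\delta_\Delta .
\end{equation}
The class $\psi$ is big, each $\psi_i$ is effective, and $\sum k\,\delta_\Delta\le2\psi$.

\subsection{Height classes}\label{ss:height}

\begin{proposition}\label{prop:height}
Let $Q$ be a $G$-invariant positive semidefinite symmetric matrix on $\RR^c$ which kills the constant vectors. Let $q_0$ be its diagonal entry. Then
\[
q_0\,\psi\ \ge\ \sum_{k\le6}(\zeta^tQ\zeta)\,\delta_\Delta .
\]
\end{proposition}

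\begin{proof}
Choose a linear map $\Phi$ from $\RR^c$ to a Euclidean space with $|\Phi(x)|^2=x^tQx$. The ramification points of $f$ form disjoint sections $p$ of $\cC\to\cX$. There are $|G|/2$ of them above $s_i$, each with conormal class $\psi_i/2$. Let $g_p\in c$ generate the stabilizer of $p$, and consider the vector-valued divisor
\[
R=\sum_p\Phi(g_p)\,[p].
\]
It has degree zero on the fibers, and $R^2$ pushes forward to $-|G|q_0\psi/4$.

The component $\widetilde Y$ contains one of the sections $p$, so it defines a divisor of $\cC$ over $\Delta$. On $\widetilde Y$, the divisor $R$ has degree $|H|\Phi(\zeta)/2$, and $\widetilde Y$ has degree $-|H|/r$. Hence adding $\frac r2\Phi(\zeta)\widetilde Y$ to $R$ increases the pushforward of the square by $\frac14|H|\,|\Phi(\zeta)|^2\delta_\Delta$. Do the same for each of the $|G|/|H|$ disjoint components above $Y$, and for each $\Delta$ with $k\le6$. We get a divisor $R'$ such that $-R'^2$ pushes forward to
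\[
\frac{|G|}4\Big(q_0\psi-\sum_{k\le6}(\zeta^tQ\zeta)\delta_\Delta\Big).
\]

Pull $\cC$ back to any complete curve meeting the interior of $\cX$. Each coordinate of $R'$ is orthogonal to a fiber of the resulting surface, so its square is nonpositive by the Hodge index theorem. The displayed class is thus nonnegative on every such curve. It is pseudo-effective by the duality with movable curves \cite{BDPP}.
\end{proof}

\subsection{Maroni classes}\label{ss:maroni}

Let $V$ be an irreducible representation of $G$ of dimension $N>1$. Put
\[
E=(f_*\cO_{\cC}\otimes V)^G,\qquad \mu=\frac{1-\chi_V}4 .
\]
The sheaf $E$ is flat over $\cX$, and has slope $-\mu b$ on the smooth fibers. For $J\subset\{1,\dots,b\}$, let $E^J\subset E$ consist of the $V$-valued functions which vanish above $s_j$ for all $j\in J$. Its colength on a fiber is $|J|\dim V^g$. This is at least $|J|$, since $g$ does not act by a scalar.

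\begin{lemma}\label{lem:spread}
On a general fiber, the degrees of the line bundle summands of $E^J$ differ by at most $2nN$.
\end{lemma}

\begin{proof}
Order the set $c$, and take the lexicographically least tuple in the braid orbit. Any entry can be moved to the left without being changed, so this tuple is sorted. Thus there is a cover in $M$ whose branch points lie in at most $n$ disjoint discs, with a single element of $c$ as local monodromy in each disc.

Let $V=V^+\oplus V^-$ be the eigenspaces of this element, and let $x_i$ be the branch points in the disc. There $E^J$ is
\[
V^+\otimes\prod_{j\in J}(x-x_j)\,\cO\ \oplus\ V^-\otimes\prod_i(x-x_i)^{1/2}\,\cO .
\]
This defines a holomorphic family of bundles on $\PP^1$ even when some $x_i$ coincide. In each disc, let all the points but one coincide. The resulting bundle $\bigoplus\cO(a_i)$, with $a_1\ge\dots\ge a_N$, has a logarithmic connection with at most $2n$ poles. Its monodromy is still irreducible.

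We now argue as in \cite{AB}. The subbundle $\bigoplus_{i\le j}\cO(a_i)$ is not preserved by the connection. Its second fundamental form is therefore nonzero, which forces $a_j-a_{j+1}\le2n-2$. The lemma follows by semicontinuity.
\end{proof}

Let $Y_\Delta\subset\cP$ be $r$ times the divisor swept out by $Y$. It is Cartier, it has degree $-1$ on $Y$, and $\pi_*(Y_\Delta^2)=-\delta_\Delta$. Let $L$ be an integral combination of the $s_i$ and the $Y_\Delta$, and write $d_\Delta$ for its degree on $Y$.

For an $H$-subrepresentation $W\subset V$, put
\[
y_W=a_W-d_\Delta-\tfrac12 .
\]
We abbreviate $y_V=k\mu-d_\Delta-\frac12$ to $y_\Delta$. The line bundle $\cO_{\widetilde Y}(-\widetilde Y)$ is given by the sum of the nodes. So Riemann--Roch on $Y$ gives, for $j\in\ZZ$ and any real $s\in[j/r,(j+1)/r)$,
\begin{equation}\label{equ:chi}
-\chi\big(W\otimes f^*L\otimes\cO_{\widetilde Y}(-j\widetilde Y)\big)^H=\sum_\alpha\Big(y_W-s+\{\alpha+s\}-\frac12\Big).
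\end{equation}

\begin{lemma}\label{lem:grr}
Let $\omega$ be the relative dualizing class of $\pi$, and put $\xi=L-\omega/2-\mu\sum s_i$. Then
\[
-c_1\big(R\pi_*(E\otimes L)\big)=\frac{N(1-\chi_V^2)}{32}\psi-\frac12\sum_\Delta\sum_\alpha\Big(\alpha-\frac12\Big)^2\delta_\Delta-\frac N2\pi_*(\xi^2),
\]
where $\alpha$ runs through the exponents of $V$ at $\Delta$.
\end{lemma}

\begin{proof}
The orbifold Grothendieck--Riemann--Roch formula of \cite{Tseng}, in degree one and genus zero, reads
\[
c_1(R\pi_*E)=\frac{N\mu}4\psi-\frac12\sum_\Delta\sum_\alpha\alpha(1-\alpha)\,\delta_\Delta .
\]
See \cite{Chiodo} for rank one, and \cite{KKZ} for the permutation representation of $\fS_d$. Next,
\[
c_1\big(R\pi_*(E\otimes L)\big)=c_1(R\pi_*E)+\frac N2\,\pi_*\Big(L\cdot\big(L-\omega-2\mu\textstyle\sum s_i\big)\Big).
\]
Indeed, replacing $L$ by $L-s_i$ lowers both sides by $Ns_i^*L+N\mu\psi_i$. Replacing $L$ by $L-Y_\Delta$ lowers both sides by $N(1+d_\Delta-k\mu)\delta_\Delta$; for the left side, sum \eqref{equ:chi} over $0\le j<r$.

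It remains to complete the square. We have $\pi_*(\omega^2)=-\delta$, and hence
\[
\pi_*\Big(\big(\omega/2+\mu\textstyle\sum s_i\big)^2\Big)=-\delta/4+(\mu-\mu^2)\psi . \qedhere
\]
\end{proof}

The bundle $E$ need not have a twist without cohomology. We correct this by a bounded number of linear conditions.

\begin{construction}\label{cons:divisor}
Choose $L$ with the following properties.
\begin{enumerate}
\item On a general fiber, the smallest summand of $E\otimes L$ has degree $0$.
\item If $k\le6$, the least $y_W$, for $W\subset V$ irreducible under $H$, lies in $[0,1)$.
\item If $k\ge7$, then $y_\Delta\in[0,1)$.
\end{enumerate}
Then $0\le y_\Delta<4$ for all $\Delta$. By Lemma \ref{lem:spread}, the number $e=h^0(E\otimes L)$ on a general fiber is at most $C$. For the same reason there is a number $j_0\le C$ such that $E^J\otimes L$ has no sections there whenever $|J|=j_0$.

Fix such a set $J$. Evaluate at the chosen points above $s_j$, for $j\in J$, and take coordinates in $V$. Among these functionals we can select $e$, at markings $i_1,\dots,i_e\in J$, so that
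\[
R\pi_*(E\otimes L)\to\bigoplus_{j=1}^es_{i_j}^*L
\]
is generically a quasi-isomorphism. Let $D_{V,J}$ be the zero divisor of its determinant.
\end{construction}

Let $e_\Delta$ be the number of indices $j$ for which $s_{i_j}$ lies on $Y$. Put $\beta=\frac1N\sum_js_{i_j}$. The class $\xi-\beta$ has degree zero on the fibers, and degree $-(y_\Delta+e_\Delta/N)$ on $Y$. Therefore
\[
\pi_*\big((\xi-\beta)^2\big)=-\sum_\Delta(y_\Delta+e_\Delta/N)^2\delta_\Delta .
\]
We also have $s_i^*\xi=s_i^*L-(\frac12-\mu)\psi_i$ and $\pi_*(\beta^2)\le0$. Substituting $\xi^2=(\xi-\beta)^2+2\xi\beta-\beta^2$ in Lemma \ref{lem:grr}, we obtain
\begin{equation}\label{equ:class}
D_{V,J}\le\frac{N(1-\chi_V^2)}{32}\psi+C\sum_{j\in J}\psi_j+\frac12\sum_\Delta\sum_\alpha\Big[\Big(y_\Delta+\frac{e_\Delta}N\Big)^2-\Big(\alpha-\frac12\Big)^2\Big]\delta_\Delta .
\end{equation}

\begin{lemma}\label{lem:vanishing}
Let $V=\bigoplus W$ be an $H$-stable decomposition with all $y_W\ge0$. Then the multiplicity of $\Delta$ in $D_{V,J}$ is at least
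\[
\frac r2\sum_W\sum_\alpha\Big[y_W^2+\|a_W+\alpha\|^2-\Big(\alpha-\frac12\Big)^2\Big],
\]
where $\alpha$ runs through the exponents of $W$.
\end{lemma}

\begin{proof}
Work over a small disc transverse to $\Delta$ at a general point. The multiplicity is at least the length of $R^1\pi_*(E\otimes L)$.

For integers $j_W\ge0$, the sheaf $V\otimes f^*L$ has the quotient $\bigoplus_WW\otimes f^*L|_{j_W\widetilde Y}$. The sum of its $G$-translates is a $G$-equivariant quotient $\cQ$. As the fibers are curves, our length is at least that of $H^1(\cQ)^G$, and so at least $-\chi(\cQ)^G$. By \eqref{equ:chi}, the last number is $r\sum_WF_W(j_W/r)$, where
\[
F_W(y)=\sum_\alpha\int_0^y\Big(y_W-s+\{\alpha+s\}-\frac12\Big)ds .
\]
The function $F_W$ is linear between consecutive multiples of $1/r$. So we can choose $j_W$ with $F_W(j_W/r)\ge F_W(y_W)$. Finally,
\[
F_W(y_W)=\frac12\sum_\alpha\Big[y_W^2+\Big(\{\alpha+y_W\}-\frac12\Big)^2-\Big(\alpha-\frac12\Big)^2\Big],
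\]
and $|\{\alpha+y_W\}-\frac12|=\|a_W+\alpha\|$.
\end{proof}

\begin{proposition}\label{prop:maroni}
For large $b$, we have
\[
\Big(1-\frac1n+\frac Cb\Big)\psi\ \ge\ \sum_{k\le6}\Big(|\zeta|^2-\frac{k^2}n+\tau\Big)\delta_\Delta .
\]
\end{proposition}

\begin{proof}
Subtract from $D_{V,J}$ the boundary components found in Lemma \ref{lem:vanishing}. We use the decomposition into irreducibles if $k\le6$, and the single summand $V$ if $k\ge7$. The result is effective. Now average over all $J$ with $|J|=j_0$.

A given index lies in $J$ with probability $j_0/b$. So $e_\Delta\neq0$ with probability at most $j_0k/b$. Since $y_\Delta$ and $e_\Delta$ are bounded and $\sum k\,\delta_\Delta\le2\psi$, the terms of \eqref{equ:class} which depend on $J$ contribute at most $(C/b)\psi$. The number $y_\Delta$ is the weighted mean of the $y_W$, and $y_W-y_\Delta=a_W-k\mu$. Hence
\begin{equation}\label{equ:one-rep}
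\Big(\frac{N(1-\chi_V^2)}{32}+\frac Cb\Big)\psi\ \ge\ \frac12\sum_{k\le6}\sum_{W}\sum_\alpha\Big[(a_W-k\mu)^2+\|a_W+\alpha\|^2\Big]\delta_\Delta .
\end{equation}
This also holds for $N=1$, where the right side vanishes.

Multiply by $32N/|G|$ and sum over all irreducible $V$. By column orthogonality, $\sum N^2\chi_V^2=|G|/n$, which gives the coefficient of $\psi$. On the right we obtain a sum over the regular representation of $G$, and the terms $\|a_W+\alpha\|^2$ give $\tau$. The element $\zeta-\frac kn\sum_{g\in c}g$ acts on $W\subset V$ by the scalar $-4(a_W-k\mu)$. Since $c$ consists of involutions, the trace of its square in the regular representation gives
\begin{equation}\label{equ:variance}
\frac{16}{|G|}\sum_VN\sum_{W}\dim W\,(a_W-k\mu)^2=|\zeta|^2-\frac{k^2}n .
\end{equation}
The proposition follows.
\end{proof}

\subsection{Covers with small monodromy on a large component}

Fix one set $J$ for each $V$, and put $D=\sum_VD_{V,J}$. By \eqref{equ:class}, we have $D\le C\psi$.

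\begin{lemma}\label{lem:small}
For each $C_0$ there is $\epsilon_0>0$ with the following property for large $b$. Suppose that, at a point of $\cX$, the base curve has a component $Z$ with at least $b-C_0$ markings, and that $f^{-1}(Z)$ is disconnected. Then $D$ has multiplicity at least $\epsilon_0b$ at this point.
\end{lemma}

\begin{proof}
Let $k$ be the number of markings on $Z$. Define $H$, $\zeta$ and $a_W$ from these markings as in Notation \ref{not:boundary}. As $H\ne G$, the support of $\zeta$ has at most $n-1$ elements. So $|\zeta|^2\ge k^2/(n-1)$.

Identity \eqref{equ:variance} remains valid, and in each $V$ the numbers $a_W-k\mu$ have mean zero. Hence there are $V$ and $W\subset V$ with $a_W-k\mu\ge k/C$. The degree of $L$ on $Z$ differs from $k\mu$ by an amount bounded in terms of $G$ and $C_0$, and $Z$ has at most $C_0$ nodes. By Riemann--Roch, the bundle on $Z$ attached to $W$, twisted by $L$, has $h^1\ge\epsilon_0b$. It is a quotient of the restriction of $E\otimes L$ to the fiber. So the matrix defining $D_{V,J}$ has corank at least $\epsilon_0b$ at our point.
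\end{proof}

\section{Boundary coefficients of the log canonical class}\label{sec:coefficients}

In the rest of the paper, Assumption \ref{assu:main} is in force.

\subsection{The local weights}

Fix $\ell$ with $9<\ell<\lambda$. For a boundary divisor with $k\le6$, put
\[
h_\Delta=\zeta^t\Lambda\zeta+\ell\tau\ \ge0 .
\]

\begin{lemma}\label{lem:positive}
If $k\in\{3,4,6\}$, then $h_\Delta>0$.
\end{lemma}

\begin{proof}
Suppose that $h_\Delta=0$. Since $\lambda>0$, the vector $\zeta$ is constant on $c$, so $H=G$. Since $\tau=0$, the element $\sigma$ is a scalar in every irreducible representation. So $\sigma$ is central, and $k(1-\chi_V)/4\in\ZZ$ for every irreducible representation $V$ of $\bar G=G/Z(G)$. The group $\bar G$ is nonabelian, because a nilpotent group with cyclic abelianization is cyclic.

Let $k=4$. Then $\chi_V\in\{0,\pm1\}$, and $\chi_V=\pm1$ forces $\dim V=1$. By column orthogonality, the centralizer of $g\in c$ in $\bar G$ has order two. Hence $\bar G=A\rtimes\{\pm1\}$, with $A$ abelian of odd order. This group is generated by four involutions with product $1$, so $A$ is generated by two elements. This was excluded.

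Let $k=3$ or $6$. Then $|\chi_V|\ge1/3$ for all $V$. By column orthogonality, the image of $c$ in $\bar G$ has at most $9$ elements. By Lemma \ref{lem:minimal}, $\bar G$ has a dihedral quotient of order $2p$. Its two-dimensional representations have $\chi_V=0$, a contradiction.
\end{proof}

Recall that $m$ denotes the order of $\rho=g_1g_2$.

\begin{lemma}\label{lem:weights}
We have the following estimates.
\begin{enumerate}
\item If $k=2$, then $h_\Delta\ge4\nu/m$, with equality exactly when $m\le2$.
\item If $k=3$ and $g_1=g_2=g_3$, then $h_\Delta=9\nu$.
\item If $k=3$, and $g_3$ is central in $H$ or $|H|=6$, then $h_\Delta>\nu$.
\item If $k=3$, $m\ge4$ is even, and $g_3g_ig_3=g_i\rho^{m/2}$ for $i=1,2$, then $h_\Delta>4\nu/m$.
\item If $k=4$, $H=\langle g_1,g_2\rangle$, and $\zeta$ is constant on the $m$ reflections of $H$, then $h_\Delta\ge16(\nu-m+1)/m$.
\end{enumerate}
\end{lemma}

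\begin{proof}
(1) The vector $\zeta$ equals $2/m$ on each of the $m$ reflections $g_1\rho^j$. Each of them fails to commute with $m'$ of the others, where $m'=m-1$ for $m$ odd and $m'=m-2$ for $m$ even. So $\zeta^t\Lambda\zeta=4(\nu-m')/m$. The two-dimensional irreducible representations of $H$ have $a_W=1/2$, with exponents $j/m$ and $1-j/m$. Therefore
\[
\tau=\frac{16}m\sum_{j=1}^{m-1}\Big(\frac12-\frac jm\Big)^2=\frac{4(m-1)(m-2)}{3m^2}.
\]
For $m\le2$ we have $m'=\tau=0$. For $m\ge3$ we have $\tau\ge4(m-1)/(9m)$, and so $\ell\tau>4m'/m$.

(2) Here $\zeta=3g_1$ and $\tau=0$.

(3) If $g_3$ is central in $H$, write $\zeta=g_3+\zeta'$. No neighbor of $g_3$ lies in $H$. So $g_3^t\Lambda\zeta'\ge0$, and $\zeta'$ is not constant on $c$. This gives $\zeta^t\Lambda\zeta>\nu$. If $|H|=6$, then $\zeta^t\Lambda\zeta=3(\nu-2)>\nu$.

(4) The element $w=\rho^{m/2}$ is central in $H$, and $g_3$ commutes with $\rho$. The vector $\zeta$ equals $2/m$ on the reflections $g_1\rho^j$, and $1/2$ on the two further elements $g_3$ and $g_3w$. These two commute with each other, and with none of the reflections. Hence
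\[
\zeta^t\Lambda\zeta=\Big(\frac12+\frac4m\Big)\nu-8+\frac8m .
\]
Consider the half of the regular representation of $H$ on which $w=-1$. Each $g_i$ is conjugate to $g_iw$, so $a_W=3/4$ for all its constituents. The element $\sigma=\rho g_3$ has even order modulo $w$, because $g_3\notin\langle\rho\rangle$. So the exponents on this half are invariant under $\alpha\mapsto\alpha+1/2$. As $\|x\|^2+\|x+\frac12\|^2\ge\frac18$, we get $\tau\ge1/2$. Thus $h_\Delta-4\nu/m>(\nu+\ell)/2-8>0$.

(5) Here $\zeta^t\Lambda\zeta=16(\nu-m')/m$.
\end{proof}

\subsection{The decomposition}

\begin{proposition}\label{prop:coefficients}
There is $\theta>0$, depending only on $G$, such that for large $b$ we have
\[
\psi-\delta\ \ge\ \theta\psi+\sum_\Delta\kappa_\Delta\delta_\Delta
\]
with coefficients satisfying the following conditions.
\begin{enumerate}
\item If $k=2$, then $\kappa_\Delta\ge2/m$.
\item If $k=3$, then $\kappa_\Delta\ge1/2$. In the situations (2), (3) and (4) of Lemma \ref{lem:weights}, we have $\kappa_\Delta\ge2$, $\kappa_\Delta\ge1$ and $\kappa_\Delta\ge1/2+2/m$ respectively.
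\item If $k=4$ or $5$, then $\kappa_\Delta\ge1$. In the situation (5) of Lemma \ref{lem:weights} with $5\le m\le7$, we have $\kappa_\Delta\ge8/m$.
\item If $k\ge6$, then $\kappa_\Delta\ge\max(2,k/10)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $\RR^c_0$. For $0\le\eta\le\lambda-\ell$, the matrix $Q=\Lambda-(\ell+\eta)\Pi$ is positive semidefinite. Add the inequality of Proposition \ref{prop:height} to $\ell$ times that of Proposition \ref{prop:maroni}. Since $\zeta^t\Pi\zeta=|\zeta|^2-k^2/n$, we get
\begin{equation}\label{equ:combined}
\Big(1+\frac Cb\Big)\psi\ge\sum_{k\le6}p_\Delta\delta_\Delta,\qquad p_\Delta=\frac{h_\Delta-\eta(|\zeta|^2-k^2/n)}{\nu-\eta(1-1/n)},
\end{equation}
provided that $\eta$ is small.

For $k\le6$, consider the numbers
\[
\kappa_\Delta(\eta,t)=(1-t)k-1+tp_\Delta .
\]
They depend only on the tuple $(g_1,\dots,g_k)$, for which there are finitely many possibilities. We have $\kappa_\Delta(0,\frac12)=k/2-1+h_\Delta/(2\nu)$. By Lemmas \ref{lem:positive} and \ref{lem:weights}, these values satisfy all the required inequalities strictly, except when $k=2$ and $m\le2$. For the second assertion of (3), we use $\nu\ge9$ and $1+8(10-m)/(9m)>8/m$.

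Now take $\eta>0$ small. For $k=2$ and $m=2$, we get $p_\Delta>2$, so this inequality becomes strict. For $k=2$ and $m=1$, we have $p_\Delta=4$ and $\kappa_\Delta(\eta,t)=1+2t$. So all the inequalities are strict once $t$ is slightly greater than $1/2$.

Put $p_\Delta=0$ for $k\ge7$. Choose $\theta>0$ small, with $t+2\theta\le0.51$, and define
\[
\kappa_\Delta=(1-t-2\theta)\frac{k(b-k)}{b-1}-1+tp_\Delta .
\]
For large $b$, the inequality of divisor classes follows from \eqref{equ:psi} and $t$ times \eqref{equ:combined}. The conditions for $k\le6$ hold by continuity. For $7\le k\le b/2$, the function $k(b-k)/(b-1)$ is increasing and at least $k/2$. Its value at $k=7$ tends to $7$. This gives (4).
\end{proof}

\section{Discrepancies and the Kodaira dimension}\label{sec:kodaira}

\subsection{Divisorial valuations}

Let $\widetilde M$ be a smooth projective model of $M$ which maps to $\oM_{0,b}/\fS_b$. Let $X'$ be its normalization in the function field of $X$. We get a finite morphism $\varphi:X'\to\widetilde M$ and a birational morphism $\varpi:X'\to X$.

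Let $F\subset X'$ be a prime divisor, with ramification index $r_F$ over $\widetilde M$. Put $v=\operatorname{ord}_F/r_F$. Let $A(v)$ be the log discrepancy of $F$ with respect to $(X,\partial X)$, divided by $r_F$. The ramification formula and \eqref{equ:psi} give
\begin{equation}\label{equ:canonical}
\varphi^*K_{\widetilde M}=\varpi^*(\psi-\delta)+\sum_Fr_F\big(A(v)-1\big)F .
\end{equation}

Take a small disc in $\widetilde M$, with coordinate $t$, transverse to $\varphi(F)$ at a general point. It lifts to a disc transverse to $F$, with coordinate $t^{1/r_F}$. The valuation $v$ is computed by the order in $t$ along such lifts.

Let $P$ be the stable $b$-pointed curve at $t=0$. The monodromy around $t=0$ is a permutation $\gamma\in\fS_b$ which fixes $[P]\in\oM_{0,b}$, and so acts on $P$. Each node of $P$ determines a boundary divisor $\Delta$. We call $u=v(\delta_\Delta)>0$ the \emph{depth} of the node, and $\kappa=\kappa_\Delta$ its \emph{coefficient}. If $\gamma^j$ acts trivially on both components through the node, then it fixes a smoothing parameter, and so $ju\in\ZZ$.

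Complete the smoothing parameters of the nodes to coordinates at $[P]$, by functions $y_j$ which the monodromy multiplies by $e^{2\pi ia_j}$, where $a_j\in[0,1)$. Put $\age(\gamma)=\sum a_j$. We have $v(y_j)\ge a_j$. The boundary and the divisors $y_j=0$ have normal crossings, and so form a log canonical pair. Hence
\begin{equation}\label{equ:age}
A(v)\ge\age(\gamma).
\end{equation}

\begin{lemma}\label{lem:age}
Let $Z$ be a component of $P$. Suppose that the least positive power of $\gamma$ preserving $Z$ acts on it with order $q\ge2$, and has $a$ free orbits of special points. Then $\age(\gamma)$ is at least
\[
\frac{a(q-1)}2-1,\qquad\frac{a(q-1)}2-\frac{q-1}q,\qquad\text{or}\qquad\frac{a(q-1)}2,
\]
according as $0$, $1$ or $2$ of the two fixed points are special. In particular, if $\age(\gamma)<1$, then $q\le4$ and $Z$ has at most $8$ special points.
\end{lemma}

\begin{proof}
The cotangent space of the stratum of $[P]$ is a direct sum over the components. The summand for $Z$ consists of the quadratic differentials with at most simple poles at the special points. If $Z$ has an orbit of length $j$, the age of $\gamma$ on the $j$ corresponding summands is at least the age of $\gamma^j$ on one of them.

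Put the fixed points at $0$ and $\infty$. A basis of eigenvectors is
\[
\frac{x^i}{\prod_{s=1}^a(x^q-\beta_s)}\Big(\frac{dx}x\Big)^2,\qquad1\le i\le aq-1,
\]
where $i=1$ is omitted if $0$ is not special, and $i=aq-1$ is omitted if $\infty$ is not special. The full list has age $a(q-1)/2$. One omission costs at most $(q-1)/q$, and the two together cost $1$.
\end{proof}

\subsection{The discrepancies}

Put $C_0=4\max(10,|G|)$. Take $\epsilon_0$ from Lemma \ref{lem:small}, and define the effective divisor
\[
\Theta=\sum_\Delta\kappa_\Delta\delta_\Delta+\frac{|G|\,C_0!}{\epsilon_0b}\,D .
\]

\begin{proposition}\label{prop:discrepancy}
For large $b$, every prime divisor $F\subset X'$ satisfies $A(v)+v(\Theta)\ge1$.
\end{proposition}

\begin{proof}
Suppose not. By \eqref{equ:age}, we then have
\begin{equation}\label{equ:small}
\age(\gamma)+\sum_{\text{nodes}}\kappa u<1 .
\end{equation}

\emph{Step 1: the central component.} By Lemma \ref{lem:age}, if a power $\gamma^j$ preserves a component, then $\gamma^{12j}$ acts trivially on it. Suppose that some node has $b/2$ markings on each side. It is unique, so $\gamma^2$ preserves both components through it, and $u\ge1/24$. As $\kappa\ge b/20$, this contradicts \eqref{equ:small}.

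So there is a unique component $Z$ such that each connected component of $\overline{P\smallsetminus Z}$ has fewer than $b/2$ markings. We call these connected components the \emph{branches}. The permutation $\gamma$ preserves $Z$. If it acts nontrivially on $Z$, then $Z$ has at most $8$ special points, and some branch has at least $b/8$ markings. Its node has $u\ge1/144$ and $\kappa\ge b/80$, again a contradiction. Hence $\gamma$ acts trivially on $Z$.

If $P=Z$, then $\gamma=1$. In that case $v$ takes integer values on the function field of $M_{0,b}$, and has its center in this smooth variety. So $A(v)\ge1$. We may thus assume that there is at least one branch.

\emph{Step 2: the monodromy of the cover.} Contract the branches. Since $\gamma$ acts trivially on $Z$, the resulting $\PP^1$-bundle descends to the $t$-disc. The branch points become Puiseux series $x_i(t)$, and each branch corresponds to a cluster of them with a common value at $t=0$.

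Consider a branch with $k$ markings, attached at a node of depth $u$ and coefficient $\kappa$. Let $Z'$ be its component meeting $Z$. The number $u$ is the least order of a difference $x_i-x_j$ in the cluster. So $\gamma$ rotates $Z'$ by $e^{2\pi iu}$, and the order $q$ of this rotation is the denominator of $u$. By Lemma \ref{lem:age}, $u\ge1/4$. Proposition \ref{prop:coefficients} gives $\kappa\ge4k/C_0$. So by \eqref{equ:small}, the branches carry fewer than $C_0$ markings in total.

The loop around $t=0$ gives a braid supported in small discs around the clusters. As the loop is closed in $M$, this braid changes the tuple of local monodromies by conjugation with some $z\in G$. The braid fixes the monodromy of every loop outside the discs. So $z$ centralizes the stabilizer of a component of $f^{-1}(Z)$.

Suppose that $z$ is not central. Then $f^{-1}(Z)$ is disconnected. By Lemma \ref{lem:small}, $D$ has multiplicity at least $\epsilon_0b$ along the whole boundary stratum of $\cX$ through our point. This stratum is smooth, and is cut out by the parameters $w$ of the nodes. Since $\gamma^{C_0!}=1$, each has $v(w)\ge1/(|G|\,C_0!)$. So $v(\Theta)\ge1$, a contradiction.

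Hence $z$ is central. Thus \emph{the tuple $(g_1,\dots,g_k)$ of a branch is fixed by the braid of that branch}. We show that any one branch now violates \eqref{equ:small}. Note that its node is a special fixed point on $Z'$.

\emph{Step 3: $k=2$.} The braid consists of $2u$ half twists. So $m$ divides $2u$, and $\kappa u\ge1$.

\emph{Step 4: $k=3$ and the branch is irreducible.} The braid is a rotation through $u$ full turns. We always have $\kappa\ge1/2$.

We first note that $\kappa\ge1$ if $\sigma$ is central in $H$. If $H$ is abelian, this is situation (3) of Lemma \ref{lem:weights}. Otherwise, $g_3=\rho^{-1}\sigma$ shows that $\rho^2=\sigma^2$ is central. So $m=4$, and we are in situation (4).

Let $q=1$. If $u\ge2$, then $\kappa u\ge1$. If $u=1$, then $\sigma$ is central in $H$, and again $\kappa u\ge1$.

Let $q=2$. Then $\age(\gamma)\ge1/2$. If $u\ge3/2$, we are done. If $u=1/2$, the square of the braid is the full twist. So $\sigma$ is central in $H$, and $\kappa u\ge1/2$.

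Let $q=3$. Then $\age(\gamma)\ge1/3$, and we are done if $u\ge4/3$. Extend the tuple to a sequence by the rule $g_ig_{i+1}g_{i+2}=\sigma$. The braid shifts this sequence by $3u$ places. If $u=1/3$, all the $g_i$ are equal, so $\kappa\ge2$. If $u=2/3$, then $g_3=g_1$ and $g_1g_2g_1=g_2g_1g_2$. So $|H|$ is $2$ or $6$, and $\kappa\ge1$. In both cases $\kappa u\ge2/3$.

\emph{Step 5: $k=3$ and the branch is reducible.} Now $u$ is an integer, and we may assume that $u=1$. The first two markings lie beyond a second node, of depth $u'\ge1/2$ and coefficient $\kappa'\ge2/m$. The braid is a full twist, composed with $2u'$ half twists of the first pair. Its invariance says that $g_3$ commutes with $\rho$ and that
\[
g_3g_ig_3=g_i\rho^{2u'+2},\qquad i=1,2 .
\]
If $\rho^{2u'+2}=1$, then $g_3$ is central in $H$ and $\kappa\ge1$. Otherwise, since $g_3^2=1$, the number $m$ is even and $2u'+2\equiv m/2\pmod m$. For $m=2$ we get $\kappa+\kappa'u'\ge\frac12+\frac12$. For $m\ge4$ we get
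\[
\kappa+\kappa'u'\ge\frac12+\frac2m+\frac{m/2-2}m=1 .
\]

\emph{Step 6: $k\ge4$.} Here $\kappa\ge1$, so $q\ne1$. If $q=4$, then $\age(\gamma)\ge3/4$ and $\kappa u\ge1/4$.

If $q=3$, Lemma \ref{lem:age} shows that the special points of $Z'$ other than the node form a single free orbit. So $3$ divides $k$, and $\kappa\ge2$. Then $\age(\gamma)+\kappa u\ge\frac13+\frac23$.

Let $q=2$. Since $\kappa u\ge1/2$, we have $\age(\gamma)<1/2$. So again the other special points of $Z'$ form a single free orbit, and $k$ is even. As $\kappa u<1$, we must have $k=4$ and $u=1/2$. The branch thus contains two pairs of markings, beyond two nodes of equal depth $u'$, and $\gamma$ exchanges them.

The braid acts by a half twist on the two products $g_1g_2$ and $g_3g_4$. So both are equal to $\rho$, and $\sigma=\rho^2$. Invariance also shows that $(g_3,g_4)$ lies in the braid orbit of $(g_1,g_2)$. So we are in situation (5) of Lemma \ref{lem:weights}. The square of the braid is a full twist, composed with $4u'$ half twists of each pair. On the first pair it acts as $4+4u'$ half twists. Hence $m$ divides $4+4u'$.

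The three nodes contribute at least $\kappa/2+4u'/m$ to \eqref{equ:small}. If $m\le4$ or $m\ge8$, the divisibility and $u'>0$ give $4u'\ge m/2$, and the contribution is at least $1$. If $5\le m\le7$, it is at least $4/m+(m-4)/m=1$. This is the final contradiction.
\end{proof}

\subsection{The Kodaira dimension}

\begin{th
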